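\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[mathscr]{eucal}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hs}{\mathscr{H}}
\newcommand{\Ss}{\mathscr{S}}
\newcommand{\Ws}{\mathscr{W}}
\newcommand{\Rs}{\mathscr{R}}
\newcommand{\Os}{\mathscr{O}}
\newcommand{\Us}{\mathscr{U}}
\newcommand{\Es}{\mathscr{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ep}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
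\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\title[The density of states over a Markov shift]{Optimal moduli of continuity for the density of states over a Markov shift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Duarte, Klein and Santos gave a locally constant potential over a mixing Markov shift whose integrated density of states does not have the modulus of continuity $(\log\frac1r)^{-\beta}$ for any $\beta>2$. For H\"older potentials we reach every $\beta>1$, which is the whole range allowed by the theorem of Craig and Simon, and we determine where this happens. Consider potentials that are H\"older of every order less than $\alpha$ over any mixing Markov shift, and let $L$ be the Lyapunov exponent. For a generic potential, the Craig--Simon modulus is attained near every energy of the spectrum with $2L\ge\alpha$. For every potential, the modulus $(\log\frac1r)^{-2}$ holds near every energy with $2L<\alpha$. In particular, $2$ is the optimal exponent for locally constant potentials.
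\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the worst possible regularity of the integrated density of states (IDS) of a random, discrete, one-dimensional Schr\"odinger operator. Random means here that the potential is obtained by sampling a H\"older function along the orbits of a Bernoulli or mixing Markov shift. The operator is fixed and only the energy varies.

W. Craig and B. Simon~\cite{CS} proved that the IDS of any bounded ergodic potential has the modulus of continuity $C(\log\frac1r)^{-\beta}$ with $\beta=1$. This is optimal for almost periodic potentials, see Z. Gan and H. Kr\"uger~\cite{GK} and A. Avila, Y. Last, M. Shamis and Q. Zhou~\cite{ALSZ}. Random potentials usually do much better. H\"older continuity is due to E. Le Page~\cite{LP} in the independent case. L. Pastur and M. Shamis~\cite{PS} recently proved it for functions of a Markov chain whose transition operator has norm less than one on the mean-zero subspace of $L^2$.

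P. Duarte, S. Klein and M. Santos~\cite{DKS} showed that H\"older continuity can fail over a mixing Markov shift. For their locally constant potential, every exponent $\beta>2$ is excluded. The exponent $2$ appears again in~\cite{BCDFK}, and it is the exponent of Dyson's singularity, see M. Kotowski and B. Vir\'ag~\cite{KV}. The accompanying singularity of the Lyapunov exponent (LE) was computed by J. De Moor, C. Sadel and H. Schulz-Baldes~\cite{DSS}. In the opposite direction, the LE of a locally constant Markov cocycle is continuous~\cite{BBB}. Pointwise logarithmic moduli for it were obtained by E. Y. Tall and M. Viana~\cite{TV} in the Bernoulli case, and by E. Y. Tall~\cite{Tall} at Markov cocycles with zero exponent, with $\beta=\frac12$. These results do not decide what happens to the IDS in the range $1<\beta\le2$.

\medskip

We settle this range. The answer depends on how the LE compares with the H\"older exponent $\alpha$ of the potential. Where $2L\ge\alpha$ on the spectrum, a generic potential attains the Craig--Simon bound (Theorem~\ref{thm1}). Where $2L<\alpha$, every potential has $\beta=2$, locally uniformly in the energy (Theorem~\ref{thm2}). Thus the theorem of~\cite{DKS} extends to all $\beta>1$ once H\"older potentials are allowed, and it extends to no $\beta\le2$ for locally constant ones. Theorem~\ref{thm2} assumes neither irreducibility, nor positivity of the LE, nor uniform fiber bunching. Under its hypothesis the LE need not even be continuous as a function of the cocycle (see the discussion in~\cite{FM}), and the proof uses analyticity in the energy.

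\medskip

Several ingredients are borrowed. Lower bounds on the IDS come from counting quasi-eigenfunctions, as in the argument of Halperin, Simon and Taylor~\cite{ST} used in~\cite{DKS}. Perturbing a cocycle on a small cylinder so as to send the unstable direction to the stable one is the Ma\~n\'e--Bochi mechanism, brought to H\"older topologies by C. Bocker-Neto and M. Viana~\cite{BV}. For Theorem~\ref{thm2} we use holonomies on Pesin blocks~\cite{V08}, their analytic dependence on the energy as in A. Avila, D. Damanik and Z. Zhang~\cite{ADZ}, the invariance principle as in~\cite{BGV}, and regeneration times in the style of~\cite{SZ}. The diffusive estimate for degenerate cocycles follows the idea of~\cite{TV,Tall}.

\section{Basic concepts}

\subsection*{Markov shifts and potentials}
Fix a finite alphabet $\Sigma$ with at least two letters and a primitive stochastic matrix $P$, where $P_{ij}$ is the probability of going from $i$ to $j$. Let $X\subset\Sigma^\Z$ be the associated subshift, $T$ the shift and $\mu$ the stationary Markov measure. Bernoulli shifts are included. There is $\rho<1$ such that $P^n$ converges at the rate $\rho^n$ and every path of length $n$ has probability $O(\rho^n)$. Birkhoff sums of locally constant functions satisfy exponential large deviation bounds.

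For $f\colon X\to\R$ put
\[
\var_nf:=\sup\{|f(x)-f(x')|\colon x_j=x'_j\text{ for }|j|\le n\},\qquad
\norm f_\gamma:=\norm f_\infty+\sup_{n\ge0}e^{\gamma n}\var_nf .
\]
For $\alpha>0$, let $\Hs^\alpha$ be the Fr\'echet space of functions with $\norm f_\gamma<\infty$ for all $\gamma<\alpha$. It is a Baire space, and it contains the $\alpha$-H\"older functions. Let $\pi_m$ collapse each cylinder on the coordinates $[-m,m]$ to one of its points. Then
\begin{equation}\label{freeze}
\var_n(f\circ\pi_m)\le\var_nf,\qquad\norm{f-f\circ\pi_m}_\infty\le\var_mf,
\end{equation}
so locally constant functions are dense in $\Hs^\alpha$.

By \emph{recoding} we mean taking overlapping blocks as new letters. It makes a given locally constant function depend on $x_0$ alone, and replaces each $\norm\cdot_\gamma$ by an equivalent norm.

\subsection*{Schr\"odinger operators and cocycles}
A continuous potential $f$ defines
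\[
[H_x\psi]_n=-\psi_{n+1}-\psi_{n-1}+f(T^nx)\psi_n,\qquad
A_z(x)=\begin{bmatrix}f(x)-z&-1\\1&0\end{bmatrix}\quad(z\in\C).
\]
Write $\vec\psi_n=(\psi_n,\psi_{n-1})$, and let $A_z^{(n)}$, $n\in\Z$, be the iterates of the cocycle. Solutions of $H_x\psi=z\psi$ satisfy $\vec\psi_n=A_z^{(n)}(x)\vec\psi_0$. We write $v\wedge v'=\det(v,v')$.

The LE is $L_f(z)=\lim\frac1n\int\log\norm{A_z^{(n)}}\,d\mu$. It is nonnegative and upper semicontinuous on $\C$. The IDS $N_f$ is the almost sure limiting distribution of the eigenvalues of the restrictions of $H_x$ to $[0,n)$. We use the same letter for the measure and its distribution function, and often drop the subscript. The following facts are standard, see~\cite{Dam}.

The measure $N_f$ has no atoms and depends weakly continuously on $f$ in the uniform norm. Its support $\Ss_f$ is the almost sure spectrum, and contains the spectrum of every $H_x$. If $E\in\Ss_f$, then $H_x\psi=E\psi$ has a nonzero bounded real solution for some $x$. The Thouless formula $L(z)=\int\log|z-E'|\,dN(E')$ holds on $\C$, and gives
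\begin{equation}\label{thouless}
L(E+i\eta)-L(E)=\frac12\int\log\Big(1+\frac{\eta^2}{(E-E')^2}\Big)\,dN(E').
\end{equation}
In particular $L>0$ off the real line.

If $T^nq=q$, the spectrum of $H_q$ is $\{|D_q|\le2\}$, where $D_q(E):=\tr A_E^{(n)}(q)$. This polynomial has degree $n$. Its zeros are real, being the eigenvalues of $H_q$ on sequences with $\psi_{j+n}=i\psi_j$.

\subsection*{Quasi-eigenfunctions}
We call $\phi\neq0$ an \emph{$(\ep,E)$-quasi-eigenfunction} if it is finitely supported and $\norm{(H_x-E)\phi}\le\ep\norm\phi$. If $H_x\psi=E\psi$ on $[a,b)$ and $b-a\ge2$, then
\begin{equation}\label{cutoff}
\norm{(H_x-E)(\psi\one_{[a,b)})}^2=|\vec\psi_a|^2+|\vec\psi_b|^2 .
\end{equation}
Quasi-eigenfunctions whose supports are at distance at least $3$ from one another are orthogonal, and so are their images under $H_x-E$. A box containing $m$ of them therefore has at least $m$ eigenvalues in $[E-\ep,E+\ep]$. Hence their frequency along a typical orbit is a lower bound for $N([E-\ep,E+\ep])$.

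\subsection*{Modulus of continuity}
A modulus of continuity is a continuous increasing function $\omega$ with $\omega(0)=0$. A function $F$ is \emph{$\beta$-log-H\"older} on a set if
\[
|F(E)-F(E')|\le C\big(\log\tfrac1{|E-E'|}\big)^{-\beta}
\]
for all $E,E'$ in the set with $0<|E-E'|\le\frac12$. It is $\beta$-log-H\"older \emph{at} $E$ if this holds with $E$ fixed. In~\cite{DKS} this property is called $(1,\beta)$-log-H\"older continuity.

For an interval $I$, write $I\to E$ when both endpoints tend to $E$. Every potential satisfies
\begin{equation}\label{CS}
\limsup_{I\to E}N(I)\log\tfrac1{|I|}\le L(E),\qquad
\lim_{r\to0}N([E-r,E+r])\log\tfrac1r=0 .
\end{equation}
Indeed, \eqref{thouless} gives $N(I)\log(\eta/|I|)\le L(E'+i\eta)$ for $E'\in I$, and we let $I\to E$ and then $\eta\to0$. The second statement holds because $\log|E-\cdot|$ is $N$-integrable.

\section{Main results}

Our first result is that both statements in~\eqref{CS} are sharp for random potentials, the first one up to a numerical factor.

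\begin{theorem}\label{thm1}
For every $\alpha>0$ there is a dense $G_\delta$ set $\Rs^\alpha\subset\Hs^\alpha$ such that each $f\in\Rs^\alpha$ has the following properties.
\begin{enumerate}[\rm(a)]
\item At every $E\in\Ss_f$ with $2L_f(E)\ge\alpha$,
\[
\frac{L_f(E)}{16}\le\limsup_{I\to E}N_f(I)\log\frac1{|I|}\le L_f(E).
\]
\item Let $F$ be the closure of $\{E\in\Ss_f\colon2L_f(E)>\alpha\}$, and let $\omega$ be any modulus of continuity with $\omega(r)\log\frac1r\to0$ as $r\to0$. Then, for $E$ in a dense $G_\delta$ subset of $F$,
\[
\limsup_{E'\to E}\frac{|N_f(E')-N_f(E)|}{\omega(|E'-E|)}=\infty .
\]
In particular, at a generic point of $F$ the IDS is not $\beta$-log-H\"older for any $\beta>1$.
\end{enumerate}
\end{theorem}

The set $F$ is nonempty for an open, nonempty set of potentials. Any given nonconstant locally constant potential lies in this open set when $\alpha$ is small (Proposition~\ref{nonempty}). This applies to the Anderson--Bernoulli model and to the example of~\cite{DKS}.

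The second result covers all the remaining energies of the spectrum.

\begin{theorem}\label{thm2}
Let $f\in\Hs^\alpha$ and $E_0\in\R$. If $2L_f(E_0)<\alpha$, then $N_f$ is $2$-log-H\"older on a neighborhood of $E_0$.
\end{theorem}

\begin{corollary}\label{corLC}
The IDS of every locally constant potential is $2$-log-H\"older on $\R$. Over every mixing Markov shift, there is a locally constant potential whose IDS is not $\beta$-log-H\"older at $0$ for any $\beta>2$.
\end{corollary}

The Thouless formula carries the dichotomy over to the LE.

\begin{corollary}\label{corLE}
Let $f\in\Rs^\alpha$. Then $L_f|_\R$ is discontinuous at every $E\in\Ss_f$ with $2L_f(E)\ge\alpha$, and it is $1$-log-H\"older near every other energy.
\end{corollary}

Below, $C$ and $c$ are positive constants that may change from line to line.

\section{A spectral lemma}

To prove Theorem~\ref{thm1} we need to know that the spectrum is not too thin near any of its points.

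\begin{lemma}\label{thick}
Given $\gamma,M>0$ there are $Q\ge1$ and $r_0>0$ with the following property. If $\norm f_\gamma\le M$, $E\in\Ss_f$ and $0<r<r_0$, then for some periodic point $q$ the spectrum of $H_q$ contains an interval $I\subset[E-r,E+r]$ of length $r^Q$.
\end{lemma}

\begin{proof}
Put $\delta=r^2$. Constants depend only on $\gamma$, $M$ and the shift. After shifting and scaling a bounded solution, we have $H_x\psi=E\psi$ with $|\vec\psi_0|=1$ and $|\vec\psi_n|\le2$ for all $n$. Let $b\ge1$ be the least integer with
\[
|\vec\psi_b|^2\le\delta^2\sum_{0\le n<b}|\vec\psi_n|^2 .
\]
For $0\le n<b$ we have $|\vec\psi_n|\ge\delta$, and then $4\ge|\vec\psi_n|^2\ge n\delta^4$. So $b$ exists and $b\le5\delta^{-4}$. Define $a\le-1$ symmetrically. By~\eqref{cutoff}, $\phi=\psi\one_{[a,b)}$ is a $(2\delta,E)$-quasi-eigenfunction.

On $[a,b]$ we have $c\delta\le|\vec\psi_n|\le2$. In orthonormal frames whose first vector is parallel to $\vec\psi_n$, the cocycle is triangular with diagonal entries $(|\vec\psi_{n+1}|/|\vec\psi_n|)^{\pm1}$. The off-diagonal entry of a product is a sum of at most $C\delta^{-4}$ terms of size at most $C\delta^{-2}$. Hence all transfer matrices inside $[a,b]$ have norm at most $C\delta^{-6}$. If the potential and the energy are changed by at most $\delta^{11}$, then expanding the products shows that this bound grows by a factor of at most $(1+C\delta^5)^{b-a}\le2$.

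Let $k=\lceil12\gamma^{-1}\log\frac1\delta\rceil$. Close up the word $x_{a-k}\cdots x_{b+k}$ by a bounded number of letters to get a periodic point $q$, and let $D=D_q$. On $[a,b]$ the potentials of $q$ and $x$ differ by at most $\delta^{11}$. Therefore, for some constant $Q_1$,
\[
\deg D\le C\delta^{-4},\qquad|D|\le\delta^{-Q_1}\ \text{ on }[E-\delta^{11},E+\delta^{11}].
\]
Also $\phi$ is a $(3\delta,E)$-quasi-eigenfunction of $H_q$ supported inside one period. So $D$ has a zero within $3\delta$ of $E$.

If $|D(E)|\le1$, put $E_1=E$. Otherwise move from $E$ in a direction in which the derivative of $|D|$ is nonpositive, up to the first point $E_1$ with $|D(E_1)|=1$. Since all zeros are real, $\log|D|$ is concave along the way, and its second derivative is at most $-(4\delta)^{-2}$ within distance $\delta$ of $E$. Beyond that distance its slope is at most $-1/(16\delta)$. Thus $E_1$ exists and $|E_1-E|\le C\delta\log\frac1\delta\le r$.

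In both cases $|D|\le\delta^{-Q_1}$ on the convex hull $J$ of $E_1$ and $E\pm\delta^{11}$. Markov's inequality for polynomials gives $|D'|\le(\deg D)^2\delta^{-Q_1-11}$ on $J$. So $|D|\le2$ on a subinterval of $J$ that contains $E_1$ and has length $r^Q$, for a suitable $Q$.
\end{proof}

For an interval $I$ let $u_I(E')=|I|^{-1}\int_I\log|E''-E'|\,dE''$. This continuous function decreases to its minimum $\log(|I|/2)-1$ and then increases. By the Thouless formula,
\begin{equation}\label{mean}
\frac1{|I|}\int_IL_f=\int u_I\,dN_f .
\end{equation}

\begin{corollary}\label{stable}
Let $f$ be H\"older, $J$ an open interval, $E\in J\cap\Ss_f$ and $L_f(E)>\ell$. There is a periodic point $q$ such that, for every continuous potential $g$ uniformly close to $f$, some $E_1\in J$ satisfies $L_g(E_1)>\ell$ and $0<|D_q(E_1)|<2$, with $D_q$ computed for $g$. In particular $E_1\in\Ss_g$.
\end{corollary}

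\begin{proof}
Take $I$ from Lemma~\ref{thick} and let $r\to0$. Then $u_I(E')\to\log|E-E'|$ for $E'\ne E$. Treating $|E-E'|\ge2r$ and $|E-E'|<2r$ separately, we get $u_I(E')\ge-Q\big|\log|E-E'|\big|-C$. By Fatou's lemma and~\eqref{mean}, the mean of $L_f$ on $I$ exceeds $\ell$ for small $r$.

The polynomial $D_q$ takes the values $0,\pm2$ finitely often. So the mean of $L_f$ also exceeds $\ell$ on some compact interval in $J$ on which $0<|D_q|<2$. By~\eqref{mean} and the weak continuity of $N_f$, both conditions persist when $f$ is perturbed.
\end{proof}

\section{Proof of Theorem~\ref{thm1}}

The construction uses a rare pattern that carries an eigenvalue very close to a fixed energy. The letter at distance $n$ from the pattern moves this eigenvalue by about $e^{-2Ln}$. We cancel the effect by adjusting the potential at the center of the pattern, and the adjustment is small in every H\"older norm of order less than $2L$.

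We use two known results for a locally constant potential $g$. First, $L_g$ is continuous on $\R$, see~\cite{BBB}. (This also follows from Theorem~\ref{thm2}, as shown in Section~\ref{sec:last}.) Second, for each $E$ the number $L_g(E)$ is a limit of Lyapunov exponents of $A_E$ along periodic orbits~\cite[Theorem 1.4]{Kal}.

\begin{proposition}\label{perturb}
Let $g$ be locally constant, $J$ an open interval, $\ell>0$ and $0<\theta<\frac14$. Assume that $L_g(E_1)>\ell$ and $0<|D_q(E_1)|<2$ for some $E_1\in J$ and some periodic point $q$. Then there are $E^*\in J$ with $L_g(E^*)>\ell$, locally constant potentials $f_k$ and numbers $\ep_k\to0$ such that
\begin{enumerate}[\rm(i)]
\item $\norm{f_k-g}_\gamma\to0$ for every $\gamma<2\ell$;
\item $\liminf N_{f_k}([E^*-\ep_k,E^*+\ep_k])\log\frac1{\ep_k}\ge\theta(1-4\theta)\ell$;
\item $\limsup\mu\{f_k\ne g\}\log\frac1{\ep_k}\le\theta\ell$.
\end{enumerate}
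\end{proposition}

\begin{proof}
Recode so that $g$ depends on $x_0$ only. Until Step 5, all operators have potential $g$.

\emph{Step 1: an eigenfunction.} Choose a periodic point $p$ whose exponent at $E_1$ exceeds $\ell$. Shrink $J$ around $E_1$ so that this property, $L_g>\ell$ and $0<|D_q|<2$ all hold throughout $J$. Let $x^*$ agree with $q$ on a long window and with $p$ outside a larger one. The essential spectrum of $H_{x^*}$ is the spectrum of $H_p$, which misses $J$. On the other hand $E_1$ is in the spectrum of $H_q$, so $H_{x^*}$ has spectrum in $J$ if the first window is long enough.

Hence $H_{x^*}$ has an eigenvalue $E^*\in J$. Its eigenfunction satisfies $|\vec\psi^*_n|\le Ce^{-\ell|n|}$ by the choice of $p$. After shifting and scaling, $\psi^*_0=1$. The point $x^*$ is not periodic, since periodic operators have no eigenvalues.

\emph{Step 2: the stable direction has no atoms.} At the energy $E^*$, the stable Oseledets direction depends only on $(x_n)_{n\ge0}$. Let $\nu_i$ be its law given $x_0=i$, and let $A_i$ be the matrix of the letter $i$. Then $\nu_i=\sum_jP_{ij}A_i^{-1}\nu_j$.

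Suppose there are atoms. Consider the largest mass of an atom of any of these measures, and let $S_i$ be the set of atoms of $\nu_i$ with that mass. Then $A_iS_i\subset S_j$ whenever $P_{ij}>0$. So all $S_i$ have the same finite positive cardinality, and they are preserved by the monodromies of periodic orbits. The monodromy of $p$ is hyperbolic, so the cardinality is at most $2$. The square of the monodromy of $q$ then fixes a real direction. This is impossible, because its trace $D_q^2-2$ lies in $(-2,2)$.

\emph{Step 3: the good set.} For large $k$, let $Z=\{x\colon x_j=x_j^*\text{ for }|j|\le k\}$. Let $K$ be the set of $x\in Z$ for which there is a real sequence $\psi=\psi^x$ that solves $H_x\psi=E^*\psi$ at all sites $n\ne0$ and satisfies
\begin{equation}\label{decay}
\psi_0=1,\qquad|\vec\psi_n|,\ |\vec\psi_{1-n}|\le ke^{-\ell n}\quad(n\ge k).
\end{equation}
Then $K$ is closed and $x^*\in K$. We claim that $\mu(K)/\mu(Z)\to1$.

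For solutions on the positive half-line, the linear functional $\vec\psi_k\mapsto\psi_0$ is the same for all $x\in Z$. Testing it on $\psi^*$ shows that its norm is at least $ce^{\ell k}$. Take $\vec\psi_k$ to be a unit stable vector at $T^kx$. Given $Z$, its direction has one of the finitely many laws $\nu_i$. By Step 2 and Oseledets' theorem, with conditional probability tending to $1$ we have
\[
|\psi_0|\ge k^{-1/2}e^{\ell k},\qquad|\vec\psi_{k+j}|\le k^{1/2}e^{-\ell j}\quad(j\ge0).
\]
Dividing by $\psi_0$ gives the right half of $\psi^x$. The left half is obtained in the same way from the reversed chain. This proves the claim.

\emph{Step 4: the correction.} For $x\in K$ put
\[
h(x)=\psi^x_1+\psi^x_{-1}+E^*-g(x).
\]
Adding $h(x)$ to the potential at the site $0$ makes $\psi^x$ an eigenfunction. In particular $h(x^*)=0$. If $x,x'\in K$ agree on $[-n,n]$ with $n\ge k$, the constancy of the Wronskian gives
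\[
|\psi_1^x-\psi_1^{x'}|=|\vec\psi^x_1\wedge\vec\psi^{x'}_1|=|\vec\psi^x_n\wedge\vec\psi^{x'}_n|\le k^2e^{-2\ell n}.
\]
The same bound holds at the site $-1$. Hence $h$ is well defined and $|h(x)-h(x')|\le2k^2e^{-2\ell n}$.

For $x\ne x'$ let $d(x,x')=e^{-2\ell n}$, where $n\ge k$ is the largest integer such that $x,x'$ agree on $[-n,n]$, and $n=k$ if there is none. Set $h=0$ outside $Z$. Then $h$ is $2k^2$-Lipschitz for this metric on $K\cup(X\setminus Z)$. Extend it to $X$ with the same Lipschitz constant. We get
\[
\norm h_\infty\le2k^2e^{-2\ell k},\qquad\var_nh\le2k^2e^{-2\ell\max(n,k)}.
\]
Define
\[
R=\lfloor\theta/\mu(Z)\rfloor,\qquad f_k=g+h\circ\pi_R,\qquad\ep_k=3ke^{-\ell R}.
\]
Item (i) follows from~\eqref{freeze}. Since $\mu(Z)$ is exponentially small in $k$, we have $R\ge k$, so $f_k=g$ outside $Z$, and $\mu(Z)\log\frac1{\ep_k}\to\theta\ell$. This gives (iii).

\emph{Step 5: counting.} Let $K'$ be the set of $x\in K$ with $T^jx\notin Z$ for $0<|j|\le2R+2$. For $x\in K'$, the potentials $f_k$ and $g$ differ on $[-R,R]$ only at the site $0$. There they differ by $h(x)$, up to an error of at most $2k^2e^{-2\ell R}$. By~\eqref{cutoff} and~\eqref{decay}, $\psi^x\one_{[-R,R]}$ is an $(\ep_k,E^*)$-quasi-eigenfunction for $f_k$. Different visits of an orbit to $K'$ give supports at distance at least $3$. Hence
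\[
N_{f_k}([E^*-\ep_k,E^*+\ep_k])\ge\mu(K').
\]

For $1\le j\le2k$ we have $\mu(T^{-j}Z\mid Z)\le C\rho^j$. For each fixed $j$ this probability vanishes when $k$ is large, because $x^*$ is not periodic. For $j>2k$ it is at most $\mu(Z)(1+C\rho^{j-2k})$. Therefore
\[
\mu(K')\ge\mu(K)-2\sum_{j=1}^{2R+2}\mu(Z\cap T^{-j}Z)\ge(1-4\theta-o(1))\,\mu(Z),
\]
which proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Take an open interval $J$ with rational endpoints, rational numbers $\kappa,\lambda$ and an integer $j\ge2$. Let $\Os(J,\kappa,\lambda,j)$ be the set of $f\in\Hs^\alpha$ for which some open interval $I\subset J$ satisfies
\[
|I|<\tfrac1j,\qquad N_f(I)\log\tfrac1{|I|}>\kappa,\qquad L_f>\lambda\text{ at some point of }I\cap\Ss_f .
\]
This set is open, by the weak continuity of $N_f$ and Corollary~\ref{stable}. Let $\Rs^\alpha$ be the complement of the union of the boundaries of these countably many open sets. It is a dense $G_\delta$.

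Fix $f\in\Rs^\alpha$. Let $Q$ be given by Lemma~\ref{thick} for the exponent $\alpha/2$ and $M=\norm f_{\alpha/2}+1$. Let $E\in J\cap\Ss_f$ with $2L_f(E)\ge\alpha$, and let $0<\theta<\frac14$. We claim that $f\in\Os(J,\kappa,\lambda,j)$ for all $j$, provided
\begin{equation}\label{params}
\kappa<\theta(1-4\theta)L_f(E),\qquad\lambda<(1-2Q\theta)L_f(E).
\end{equation}
It is enough to approximate $f$ by elements of this set in the norm $\norm\cdot_\gamma$, for any given $\gamma\in(\alpha/2,\alpha)$.

Choose $\ell\in(\gamma/2,L_f(E))$ so that~\eqref{params} holds with $\ell$ in place of $L_f(E)$. By Corollary~\ref{stable}, Proposition~\ref{perturb} applies to every locally constant $g$ close to $f$. Put $I_k=(E^*-3\ep_k,E^*+3\ep_k)$. By (ii), $N_{f_k}(I_k)\log\frac1{|I_k|}>\kappa$ for large $k$. By (i), (ii) and Lemma~\ref{thick}, $I_k\cap\Ss_{f_k}$ contains an interval $I_k'$ of length $\ep_k^Q$.

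By the rank inequality for eigenvalue counting functions, the distribution functions $N_{f_k}$ and $N_g$ differ by at most $\mu\{f_k\ne g\}$. Integrating by parts in~\eqref{mean}, we obtain
\[
\frac1{|I_k'|}\int_{I'_k}L_{f_k}\ge\frac1{|I_k'|}\int_{I_k'}L_g-\mu\{f_k\ne g\}\Big(2Q\log\frac1{\ep_k}+C\Big).
\]
By (iii) and the continuity of $L_g$, the right side exceeds $\lambda$ for large $k$. Thus $f_k\in\Os(J,\kappa,\lambda,j)$, and the claim follows from (i).

Taking $\theta=\frac18$ and shrinking $J$ to $E$ gives the lower bound in (a). The upper bound is~\eqref{CS}.

For (b), let $V_j$ be the union of the open intervals $I$ with $|I|<1/j$ and $N_f(I)>j\,\omega(|I|)$. If $J$ meets $F$, it contains some $E\in\Ss_f$ with $2L_f(E)>\alpha$. For small $\theta$ we can then satisfy~\eqref{params} with $\kappa>0$ and $\lambda>\alpha/2$. The claim gives arbitrarily short intervals $I\subset J$ that meet $F$ and have $N_f(I)\log\frac1{|I|}>\kappa$. So each $V_j\cap F$ is open and dense in $F$, and $\bigcap_jV_j\cap F$ is a dense $G_\delta$ in $F$. If $E$ lies in one of the intervals defining $V_j$, then one of its endpoints $E'$ satisfies $|N_f(E')-N_f(E)|>\frac j2\,\omega(|E'-E|)$. This proves (b). For its last sentence, take $\omega(r)=(\log\frac1r\,\log\log\frac1r)^{-1}$ near $0$.
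\end{proof}

\section{An induced cocycle}

In this section and the next two we fix $f\in\Hs^\alpha$, $E_0\in\R$ and numbers $\gamma',\gamma$ with
\[
2L(E_0)<\gamma'<\gamma<\alpha .
\]
We first replace $A_z$ by a cocycle that is driven by independent words and does not depend on the future. We write $|w|$ for the number of letters of a word $w$.

\begin{proposition}\label{induce}
After a recoding, there are a complex disc $U$ centered at $E_0$ and a constant $C_0$ such that, for every $k$, there are a set $\Lambda\subset X$ of positive measure and a countable set $\Ws$ of words with the following properties.
\begin{enumerate}[\rm(1)]
\item The words read between consecutive returns to $\Lambda$ are i.i.d.\ under $\mu(\,\cdot\mid\Lambda)$. Their law has support $\Ws$, and $|w|$ has finite moments of all orders.
\item All words of $\Ws$ have the same first $k$ letters and the same last $k$ letters.
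\item Every bi-infinite concatenation $x$ of words of $\Ws$, with a word starting at $0$, lies in $X$ and satisfies $\norm{A_z^{(n)}(x)}^2\le C_0e^{\gamma'|n|}$ for all $n\in\Z$ and $z\in U$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $n_0$ with $\frac2{n_0}\int\log\norm{A_{E_0}^{(n_0)}}\,d\mu<\gamma'$. By continuity there are a disc $U$ and a locally constant $\xi$ with $\int\xi\,d\mu>0$ and $\frac2{n_0}\log\norm{A_z^{(n_0)}}\le\gamma'-\xi$ for $z\in U$. Averaging over the $n_0$ ways of cutting a product into blocks of length $n_0$, we get
\begin{equation}\label{subadd}
2\log\norm{A_z^{(n)}(x)}\le\gamma'n-\sum_{0\le j<n}\xi(T^jx)+C\qquad(n\ge0).
\end{equation}
Some periodic orbit has a positive average of $\xi$. Replace $\xi$ by its Birkhoff average over the period of this orbit. Then~\eqref{subadd} still holds, and $\xi>0$ along the orbit. Recode so that $\xi=\xi(x_0)$, and let $o$ be a letter of the orbit.

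Let $\Lambda_0$ be the set of $x$ with $x_0=o$ such that the sums of $\xi(x_j)$ over $[0,n)$ and over $[-n,0)$ are nonnegative for all $n\ge1$. It has positive measure: follow the periodic orbit for a long time in both directions, and note that the later partial sums are almost surely bounded below. By~\eqref{subadd}, the bound in (3) holds on $\Lambda_0$.

Call a word $w$ good if it starts with $o$, the word $wo$ is allowed, and all prefixes and suffixes of $w$ have nonnegative $\xi$-sum. Let $\Ws_0$ consist of the good words that are not concatenations of shorter good words. The first return words of $\Lambda_0$ lie in $\Ws_0$. Conversely, inserting words $w_1,\dots,w_m\in\Ws_0$ at the origin of a point of $\Lambda_0$ gives a point of $\Lambda_0$ whose first return words are $w_1,\dots,w_m$. Every such point arises in this way. By the Markov property these points have measure $\mu(\Lambda_0)\prod p(w_i)$, where $p(w)$ is the probability of the path $wo$. So the return words are i.i.d.

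For the moments, let $\Lambda^m\supset\Lambda_0$ be defined by the conditions with $n\le m$ only. It depends on the coordinates in $[-m,m]$, and $\mu(\Lambda^m\setminus\Lambda_0)\le Ce^{-cm}$ by large deviations. By mixing, for large $m$ the probability of missing $\Lambda_0$ at all the times $3m,6m,\dots,3m^2$ is at most $(1-\mu(\Lambda_0)/2)^m+Cme^{-cm}$. Hence the return time has all moments.

To obtain (2), pick distinct $a,b\in\Ws_0$. Let $\Lambda\subset\Lambda_0$ consist of the points at the middle of an occurrence of $a^kb^k$ in the sequence of return words. Such occurrences cannot overlap, so the new return words are again i.i.d. The number of old words in a new word has an exponential tail, so all moments remain finite.
\end{proof}

From now on $x$ denotes a left-infinite sequence of words of $\Ws$ (a \emph{past}), $y$ a right-infinite one (a \emph{future}), and $w$ a finite string of words. A pair $(x,y)$ is a point of $X$. The symbols $\Pp$ and $\EE$ refer to i.i.d.\ words, and $\bar\tau$ is the mean length of a word.

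Define the holonomies
\[
h^s_{x\to x'}(y)=\lim_{n\to\infty}A_z^{(n)}(x',y)^{-1}A_z^{(n)}(x,y),\qquad
h^u_{y\to y'}(x)=\lim_{n\to\infty}A_z^{(-n)}(x,y')^{-1}A_z^{(-n)}(x,y).
\]
By (2) and (3), consecutive terms differ by at most $Ce^{\gamma'n}e^{-\gamma(n+k)}$, with $C$ independent of $k$. So the limits exist, are holomorphic in $z\in U$, are real for real $z$, and lie within $Ce^{-\gamma k}$ of the identity.

Fix a past $x_*$ and a future $y_*$, and set
\[
\Theta^-(x,y)=h^s_{x\to x_*}(y_*)\,h^u_{y\to y_*}(x),\qquad
\Theta^+(x,y)=h^u_{y\to y_*}(x_*)\,h^s_{x\to x_*}(y),
\]
and $\Phi=\Theta^+(\Theta^-)^{-1}$. Then $\Phi(x_*,y)=\Phi(x,y_*)=\Id$. We fix $k$ so large that
\begin{equation}\label{near}
\norm{\Phi-\Id}<1 .
\end{equation}
If $(x,y)$ and $(x',y')$ share $m$ words on each side of the origin, then
\begin{equation}\label{holder}
\norm{\Phi(x,y)-\Phi(x',y')}\le Ce^{-cm}.
\end{equation}
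Indeed, each holonomy is within $Ce^{-(\gamma-\gamma')n}$ of its $n$-th approximant, which changes by at most $C^ne^{-\gamma m}$ if $1\le n\le m$. Take $n$ to be a small multiple of $m$.

By the equivariance of the holonomies, the matrices
\begin{align*}
B(x,w)&=\Theta^-(xw,y)\,A_z^{(|w|)}(x,wy)\,\Theta^-(x,wy)^{-1},\\
\check B(w,y)&=\Theta^+(xw,y)\,A_z^{(|w|)}(x,wy)\,\Theta^+(x,wy)^{-1}
\end{align*}
do not depend on $y$ and on $x$, respectively. We add a subscript to show the energy when needed. Both are cocycles over the shift on $\Ws^\Z$, with exponent $\bar\tau L(z)$. After shrinking $U$, the norms of $B$, $\check B$ and $\partial_zB$ are at most $C^{|w|}$. The two cocycles are related by
\begin{equation}\label{G}
G(x,w,y):=\Phi(xw,y)\,B(x,w)=\check B(w,y)\,\Phi(x,wy).
\end{equation}
Putting $y=y_*$ and comparing with the case $x=x_*$, we get
\begin{equation}\label{past}
B(x,w)=B(x_*,w)\,\Phi(x,wy_*).
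\end{equation}

\begin{definition}
An energy $z\in U$ is \emph{elementary} if some set of one or two points of $\C\Pp^1$ is invariant under all the matrices $B_z(x,w)$.
\end{definition}

\section{A probabilistic lemma}

In this section we assume that some $z_1\in U$ is not elementary. If $E_0$ is not elementary, we take $z_1=E_0$ and put $d(E)=\frac12$. Otherwise we put $d(E)=|E-E_0|$. The next lemma says that a given vector is unlikely ever to be contracted by a large power of $d(E)$.

\begin{lemma}\label{escape}
There are $r,K>0$ with the following property. Let $E\in\R$ and $s\ge1$ satisfy $|E-E_0|<r$ and $d(E)\ge e^{-s}$. Then for every past $x$, every unit vector $v\in\R^2$ and every $t>0$,
\[
\Pp\big[\,\exists j\colon\ |w_1|,\dots,|w_j|\le s\ \text{ and }\ |B_E(x,w_1\cdots w_j)v|\le e^{-t}\,\big]\le4\cdot2^{-t/(Ks)} .
\]
\end{lemma}

Its proof comes after two propositions. The first uses Ledrappier's invariance principle (\cite{Led}, see also~\cite[Theorem 7.2]{Vbook}), which we state. Let $A$ be a log-integrable $\SL_2(\R)$ cocycle with zero exponent over a probability preserving map $S$, not necessarily invertible. Then the conditional measures of any invariant lift of the base measure to the projective bundle satisfy $A(\omega)m_\omega=m_{S\omega}$ almost everywhere.

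\begin{proposition}\label{atoms}
Suppose $z$ is not elementary. Then $L(z)>0$. For almost every $x$, the law of the stable direction of $B_z$ given $x$ has no atoms. For almost every $y$, the law of the unstable direction of $\check B_z$ given $y$ has no atoms.
\end{proposition}

\begin{proof}
We first show that there are no measurable families $\nu_x$, $m_y$ of probability measures on $\C\Pp^1$ such that, almost everywhere,
\begin{equation}\label{su}
\Phi(x,y)\,\nu_x=m_y,\qquad B(x,w)\,\nu_x=\nu_{xw}.
\end{equation}
Suppose there are. By Fubini's theorem, the first identity gives continuous versions of both families. For these versions~\eqref{su} holds everywhere. Taking $y=y_*$ shows that $\nu_x$ is constant, so the group generated by the matrices $B(x,w)$ preserves a probability measure. If the group is unbounded, this measure is carried by at most two points (Furstenberg's lemma). If it is bounded, then $L(z)=0$, so $z$ is real, and a bounded subgroup of $\SL_2(\R)$ fixes a point of the upper half-plane. Either way $z$ is elementary, a contradiction.

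Now let $m_y$ be any family with $\check B(w,y)m_{wy}=m_y$, and put $\nu_x=\EE_y[\Phi(x,y)^{-1}m_y]$. By~\eqref{G},
\begin{equation}\label{mart}
\EE_y\big[\Phi(x,y)^{-1}m_y\bigm|y\text{ begins with }w\big]=B(x,w)^{-1}\nu_{xw}.
\end{equation}
Averaging over one word $w$ gives
\begin{equation}\label{stat}
\nu_x=\EE_w\big[B(x,w)^{-1}\nu_{xw}\big].
\end{equation}

Suppose $L(z)=0$, so that $z$ is real. The projective action of $\check B$ over the map $wy\mapsto y$ has an invariant lift of the base measure, by compactness. The invariance principle then provides a family $m_y$ as above. Equation~\eqref{stat} says that $\nu_x$ defines an invariant measure for $B^{-1}$ over the map $xw\mapsto x$. A second application of the principle gives $B(x,w)^{-1}\nu_{xw}=\nu_x$. By~\eqref{mart} and martingale convergence, $\Phi(x,y)^{-1}m_y=\nu_x$. This is~\eqref{su}, which is impossible. Hence $L(z)>0$.

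We can therefore take $m_y$ to be the Dirac mass at the stable direction of $\check B$. Then $\nu_x$ is the law of the stable direction of $B$ given $x$. Consider the function $a_x\colon v\mapsto\nu_x(\{v\})$ as an element of $\ell^2(\C\Pp^1)$. By~\eqref{stat}, it is the average of the functions $a_{xw}\circ B(x,w)$. Since $xw$ and $x$ have the same law, $\EE\norm{a_{xw}}^2=\EE\norm{a_x}^2$. Strict convexity forces $a_{xw}\circ B(x,w)=a_x$ for almost every $x$ and all $w$.

By~\eqref{mart}, the event that the stable direction at $(x,y)$ equals a given $v$ is then independent of every finite prefix of $y$. So it has probability $0$ or $1$. Thus $\norm{a_x}\in\{0,1\}$, and this invariant function is almost everywhere constant. The value $1$ would give~\eqref{su}, so the value is $0$. The last assertion follows by reversing time, under which~\eqref{su} is symmetric by~\eqref{G}.
\end{proof}

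Take a random past $x$, a random future $y$ and four random strings $w^1,\dots,w^4\in\Ws^m$, all independent. Regard $2\times2$ matrices as vectors of $\C^4$, and define the random holomorphic function
\[
\Delta(z)=\det\big(G_z(x,w^1,y),\dots,G_z(x,w^4,y)\big).
\]

\begin{proposition}\label{det}
For every $\epsilon>0$ there are integers $m,q\ge1$ such that $\Pp[\,|\Delta(E)|\ge d(E)^q\,]\ge1-\epsilon$ whenever $|E-E_0|<1/q$.
\end{proposition}

\begin{proof}
Work at $z_1$, fix a typical pair $(x,y)$, and let $m\to\infty$. Split $w\in\Ws^m$ into halves, $w=w'w''$. The norm of $G(x,w,y)$ tends to infinity in probability. By~\eqref{near}, \eqref{G} and Oseledets' theorem, its most contracted direction is close in probability to that of $B(x,w')$. Likewise, the image of its most expanded direction is close to the corresponding image for $\check B(w'',y)$. These two directions are independent, and they converge in law to the two laws of Proposition~\ref{atoms}.

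Hence the projective class of $G(x,w,y)$ converges in law to that of a rank one matrix whose kernel and image are independent and have no atoms. By Fubini's theorem, such a matrix lies in any given hyperplane of $\C^4$ with probability zero. Four independent copies are thus almost surely linearly independent. This is an open condition, so $\Pp[\Delta(z_1)\ne0]\to1$.

Fix $m$ with $\Pp[\Delta(z_1)\ne0]>1-\epsilon$. On this event $\Delta$ vanishes to finite order at $E_0$, and does not vanish there if $z_1=E_0$. So this event is contained in the increasing union, over $q$, of the events that $|\Delta(E)|\ge d(E)^q$ for all $|E-E_0|<1/q$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{escape}]
Take $m,q$ from Proposition~\ref{det} with $2\epsilon=32^{-4}$, and put $r=1/q$. We claim that, if $K$ is large, then for every $x$ and every unit $v$,
\begin{equation}\label{exit}
\Pp\big[\log|B(x,w_1\cdots w_j)v|\text{ first leaves }(-2Ks,Ks)\text{ at the lower end}\big]\le\tfrac1{16}.
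\end{equation}

Write the future as $uwy$, with $u\in\Ws^{\lceil K_1s\rceil}$ and $w\in\Ws^m$. Take independent copies $w^1,\dots,w^4$ of $w$. Let $G_i=G(xu,w^i,y)$ and $\Delta'=\det(G_1,\dots,G_4)$. If $x$ is replaced by an independent random past, then $\Delta'$ acquires the law of $\Delta(E)$. By~\eqref{holder} and~\eqref{G}, this replacement changes $\Delta'$ by at most $C^{|w^1|+\dots+|w^4|}e^{-cK_1s}$. We may therefore fix $K_1$, independently of $x$, $s$ and $E$, so that
\begin{equation}\label{detlow}
\Pp\big[\,|\Delta'|\ge\tfrac12e^{-qs}\,\big]\ge1-2\epsilon .
\end{equation}

Next fix $K_2$ with $\Pp[\,|uw|>K_2s\,]\le\frac1{32}$, and $K_3$ such that $\norm B\le e^{K_3s}$ on strings of at most $K_2s$ letters. Let $\Es$ be the intersection of the event in~\eqref{exit} with $\{|uw|\le K_2s\}$. If $K>K_3$, then on $\Es$ the exit occurs after $uw$ has been read.

Suppose that all four futures $uw^iy$ belong to $\Es$. Put $v'=B(x,u)v$ and $g_i=G_iv'$. For any splitting $y=y'y''$, equation~\eqref{G} gives
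\[
\check B(y',y'')\,g_i=\Phi(xuw^iy',y'')\,B(x,uw^iy')\,v .
\]
Given $i\ne j$, let $y'$ end at the earlier of the two exit times. Then one of the vectors $\check Bg_i$, $\check Bg_j$ has norm at most $2e^{-2Ks}$, and the other has norm at most $2e^{Ks}$. Hence $|g_i\wedge g_j|\le4e^{-Ks}$.

Choose $v''$ with $v'\wedge v''=1$ and $|v''|\le e^{K_3s}$. Up to sign, $\Delta'$ is the determinant with rows $(g_i,G_iv'')$, and $|G_iv''|\le2e^{2K_3s}$. Laplace expansion along the first two columns gives
\[
|\Delta'|\le96\,e^{(4K_3-K)s}.
\]
For large $K$ this is less than $\frac12e^{-qs}$. By Jensen's inequality and~\eqref{detlow},
\[
\Pp(\Es)^4\le\EE\big[\Pp(\Es\mid u,y)^4\big]\le2\epsilon .
\]
Thus $\Pp(\Es)\le\frac1{32}$, and~\eqref{exit} follows.

Now restart at each exit time, with the current past and the normalized current vector. Let $Y_i$ be the logarithm of the norm of the unnormalized vector at the $i$-th exit, with $Y_0=0$. Put $M_i=2^{-Y_i/(Ks)}$, and $M_i=0$ if this exit never occurs or if a word longer than $s$ has been read by then. For large $K$, a word of length at most $s$ changes the logarithm of the norm by at most $Ks$. So a lower exit multiplies $M_i$ by at most $8$, and an upper exit by at most $\frac12$. By~\eqref{exit}, $M_i$ is a nonnegative supermartingale with $M_0=1$. On the event in the lemma, $\sup_iM_i\ge2^{t/(Ks)-2}$. The maximal inequality finishes the proof.
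\end{proof}

\section{Proof of Theorem~\ref{thm2}}

We begin with the case left out of the previous section.

\begin{proposition}\label{allelem}
If every $z\in U$ is elementary, then $N$ is H\"older continuous near $E_0$.
\end{proposition}

\begin{proof}
An invariant set of one or two points is the same thing as a binary quadratic form that is invariant up to scalars. For finitely many matrices, the existence of such a form is expressed by polynomial equations in their entries, by elimination theory. For the matrices $B_z(x,w)$ these equations hold identically in $z$. So they hold over the algebraically closed field of convergent Puiseux series at $E_0$. By the Noetherian property, a single form over this field is invariant under all the $B(x,w)$.

Thus, writing $z=E_0+\zeta^m$ for some $m$, there are nonvanishing holomorphic vectors $e_1(\zeta),e_2(\zeta)$ near $\zeta=0$, possibly equal, whose lines are permuted by each $B(x,w)$. The permutation does not depend on $\zeta$.

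Suppose the two lines are not identical. Pick $\zeta$ such that they differ and $z$ is not real. Then $L(z)>0$, and the growth rates along the two lines add up to zero. So almost surely exactly one of them is stable. This selects an index $i(x,y)$, and the line field spanned by $e_{i(x,y)}(\zeta)$ is invariant for every $\zeta$. If the lines are identical, take $i=1$.

The cocycle acts on this field by a nonvanishing holomorphic multiplier $a(\zeta)$, with $\big|\log|a|\big|\le C|w|$. Hence $\EE\log|a(\zeta)|$ is harmonic, and its absolute value is $\bar\tau L(z)$. So $L$ is $\frac1m$-H\"older on a complex neighborhood of $E_0$. By~\eqref{thouless}, $N([E-\eta,E+\eta])\le C\eta^{1/m}$ for $E$ near $E_0$ and small $\eta$.
\end{proof}

From now on we assume that some energy in $U$ is not elementary, so that Lemma~\ref{escape} applies. Let $E$ be real with $|E-E_0|<r$, and let $t$ be large. Constants, and the meaning of large, do not depend on $E$. Put $n=\lceil t^2\rceil$. We will show that a box of $n$ words has on average a bounded number of eigenvalues within $e^{-2t}$ of $E$.

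Given a past $x$ and words $w_1,w_2,\dots$, put $B_j=B_E(xw_1\cdots w_{j-1},w_j)$. Let $\bar n$ be the largest $j\in[0,n]$ such that $|w_1|,\dots,|w_j|\le\sqrt t$. Thus $\norm{B_j^{\pm1}}\le C^{\sqrt t}$ for $j\le\bar n$.

\begin{definition}
An \emph{$s$-chain} on $[a,b]$ is a sequence $\phi_a,\dots,\phi_b\in\R^2$ with $|\phi_j|\le1$ and $|\phi_j-B_j\phi_{j-1}|\le e^{-s}$. The interval $[a,b]$ is \emph{$s$-resonant} if it carries an $s$-chain with $\phi_a=\phi_b=0$ and $\max_j|\phi_j|=1$.
\end{definition}

Let $\sigma_0=0$, and let $\sigma_{i+1}$ be the least $b$ for which $[\sigma_i,b]$ is $s$-resonant. These are stopping times, possibly infinite. Put
\[
R_E(s)=\max\{i\colon\sigma_i\le\bar n\}.
\]
An interval that contains a resonant interval is resonant. So $R_E(s)$ is the largest number of $s$-resonant subintervals of $[0,\bar n]$ with disjoint interiors, and it is nonincreasing in $s$.

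We call $0$, $\bar n$ and the times $\sigma_i-1,\sigma_i$ with $1\le i\le R_E(s)$ the \emph{$s$-cuts}. By the minimality of the $\sigma_i$,
\begin{equation}\label{cuts}
\text{no $s$-chain on $[0,\bar n]$ with $\max\nolimits_j|\phi_j|=1$ vanishes at all the $s$-cuts.}
\end{equation}

\begin{lemma}\label{count}
$N([E-e^{-2t},E+e^{-2t}])\le Ct^{-2}\,(1+\EE R_E(t))$.
\end{lemma}

\begin{proof}
Let $\tau_j=|w_1\cdots w_j|$. Let $\mathcal N$ be the number of eigenvalues in the given interval of the restriction of $H$ to $[0,\tau_n)$. Cut the half-line into boxes of $n$ words. Each cut is a perturbation of rank two, so by the ergodic theorem the left side is at most $(\EE\mathcal N+4)/(n\bar\tau)$. Since $\mathcal N\le\tau_n$ and $|w|$ has all moments, the event $\bar n<n$ contributes $O(1)$ to $\EE\mathcal N$. It remains to show that $\mathcal N\le4R_E(t)+4$ when $\bar n=n$.

If this fails, the span of the corresponding eigenvectors contains a real unit vector $\psi$ with $\vec\psi_{\tau_j}=0$ at every $t$-cut $j$. At each site of the box, $|(H-E)\psi|\le e^{-2t}$. Let $\phi_j=\Theta^-\vec\psi_{\tau_j}$, with $\Theta^-$ evaluated at the $j$-th return to $\Lambda$. Propagating across single words gives
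\[
|\phi_j-B_j\phi_{j-1}|\le C^{\sqrt t}e^{-2t},\qquad1=\norm\psi\le C^{\sqrt t}\big(\max\nolimits_j|\phi_j|+e^{-2t}\big).
\]
So $\phi/\max_j|\phi_j|$ is a $t$-chain, which contradicts~\eqref{cuts}.
\end{proof}

Near an elementary energy, resonances of depth $s$ are about $s^2$ apart or more.

\begin{lemma}\label{diffusive}
If $E_0$ is elementary, $t^{2/3}\le s\le t$ and $|E-E_0|\le e^{-s}$, then $\EE R_E(s)\le Ct^2/s^2$.
\end{lemma}

\begin{proof}
For $j\le\bar n$, the matrices $B_j$ at $E$ and at $E_0$ differ by at most $C^{\sqrt t}e^{-s}$. Hence $R_E(s)\le R_{E_0}(s/2)$, and we work at $E_0$. We claim that there is $K'$ such that, for every past $x$ and every $k\ge1$,
\begin{equation}\label{diff}
\Pp\big[\,[0,k]\text{ is $K'\sqrt k$-resonant}\,\big]\le\tfrac12 .
\end{equation}
Assume this, and take $k=\lfloor(s/(2K'))^2\rfloor$. Given the history up to $\sigma_i$, the gap $\sigma_{i+1}-\sigma_i$ exceeds $k$ with probability at least $\frac12$. At most $n/k+1$ such gaps start in $[0,n]$. So $\EE R_{E_0}(s/2)\le2(n/k+1)$, as required.

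To prove~\eqref{diff}, make a constant complex change of basis so that the matrices $B(x,w)$ are either all upper triangular, or all diagonal or antidiagonal. By~\eqref{past} the matrices $\Phi(x,wy_*)$ have the same form. They are never antidiagonal, since their trace is nonzero by~\eqref{near}. So whether $B(x,w)$ is antidiagonal depends on $w$ only. Put $\chi(w)=-1$ if it is, and $\chi(w)=1$ otherwise.

Let $Y(x,w)$ be the logarithm of the norm of the first column of $B(x,w)$. Uniformly over all strings,
\[
Y(x,ww')=Y(x,w)+\chi(w)Y(xw,w'),\qquad Y(x,w)=Y(x_*,w)+O(1),
\]
the second identity by~\eqref{past}. With $\bar\chi=\EE\chi(w_1)$, the numbers $b_k=\EE Y(x_*,w_1\cdots w_k)$ therefore satisfy
\[
b_{j+k}=b_j+\bar\chi^{\,j}b_k+O(1).
\]
If $\bar\chi=1$, this gives $b_k=k\lambda+O(1)$ for some $\lambda$. If $\bar\chi<1$, it gives both $b_{k+1}=b_k+O(1)$ and $b_{k+1}=\bar\chi b_k+O(1)$. Then $b_k=O(1)$, and we put $\lambda=0$.

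Write $Y_j=Y(x,w_1\cdots w_j)$. In both cases
\[
\EE[Y_k\mid w_1,\dots,w_j]=Y_j+(k-j)\lambda+O(1).
\]
This martingale has increments $O(|w_j|)$. By the inequalities of Doob and Chebyshev, with probability at least $\frac12$ we have
\[
|Y_j-j\lambda|\le C\sqrt k\quad\text{and}\quad|w_j|\le C\sqrt k\qquad(1\le j\le k).
\]

Assume these bounds. Exchange the two coordinates at the times $j$ with $\chi(w_1\cdots w_j)=-1$. Each $B_j$ becomes upper triangular, with norm at most $e^{C\sqrt k}$ and diagonal entries of modulus $e^{\pm(Y_j-Y_{j-1})}$. Consider a scalar sequence with $u_0=u_k=0$ and $u_j=a_ju_{j-1}+\eta_j$, where $|a_j|=e^{\pm(Y_j-Y_{j-1})}$ with a fixed sign. Solving forward if $\pm\lambda\le0$, and backward otherwise, gives $\max|u_j|\le ke^{C\sqrt k}\max|\eta_j|$. Apply this to the second and then to the first coordinate of an $s'$-chain that vanishes at $0$ and $k$. We get $\max|\phi_j|\le e^{C\sqrt k}e^{-s'}$, which proves~\eqref{diff}.
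\end{proof}

Beyond the scale $d(E)$, only a small fraction of the resonances become much deeper.

\begin{lemma}\label{thin}
If $t^{2/3}\le s\le t/10$ and $d(E)\ge e^{-s}$, then $\EE R_E(t)\le4\cdot2^{-t/(8Ks)}\,\EE R_E(s)$.
\end{lemma}

\begin{proof}
Let $\sigma_i$ be the stopping times for $s$. Call $\sigma_i\le\bar n$ \emph{charged} if some $t$-chain $\phi$ on $[0,\bar n]$ vanishes at both ends and has $|\phi_{\sigma_i}|\ge e^{-2s}$.

Every $t$-resonant interval in $[0,\bar n]$ has a charged time in its interior. To see this, extend its chain by zero. If $|\phi_{\sigma_i}|<e^{-2s}$ for all $i$, then $|\phi_j|\le C^{\sqrt t}e^{-2s}$ at every $s$-cut $j$. Replacing these values by zero gives an $s$-chain that contradicts~\eqref{cuts}. So $R_E(t)$ is at most the number of charged times. It now suffices to show that, given the history up to a time $\sigma=\sigma_i\le\bar n$, this time is charged with probability at most $4\cdot2^{-t/(8Ks)}$.

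Using only this history, choose a $t$-chain $\phi'$ on $[0,\sigma]$ with $\phi'_0=0$ and $|\phi'_\sigma|\ge e^{-2s}$. If there is none, $\sigma$ is not charged. Put
\[
v_\sigma=\phi'_\sigma/|\phi_\sigma'|,\qquad v_j=B_jv_{j-1}\quad(j>\sigma).
\]
By Lemma~\ref{escape}, it is enough to prove that if $\sigma$ is charged, then $|v_j|\le e^{-t/8}$ for some $j\in[\sigma,\bar n]$.

Suppose instead that $\phi$ charges $\sigma$ and that $|v_j|>e^{-t/8}$ throughout $[\sigma,\bar n]$. The quantity $\phi_j\wedge\phi'_j$ vanishes at $0$ and changes by at most $3e^{-t}$ at each step. Hence $|v_\sigma\wedge\phi_\sigma|\le3ne^{2s-t}$. Write $\phi_j=a_jv_j+p_j$ with $p_j\perp v_j$. Then $|p_j|=|v_j\wedge\phi_j|/|v_j|$ and $|a_\sigma|\ge\frac12e^{-2s}$. The chain condition gives
\[
|v_j\wedge\phi_j-v_{j-1}\wedge\phi_{j-1}|\le e^{-t}|v_j|,\qquad
|a_j-a_{j-1}|\le\frac{C^{\sqrt t}|p_{j-1}|+e^{-t}}{|v_j|}.
\]

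Assume that $|a_i|\ge\frac14e^{-2s}$ for $\sigma\le i<j$. For these $i$, the bound $|\phi_i|\le1$ implies $|v_i|\le4e^{2s}$, and so $|v_i\wedge\phi_i|\le7ne^{2s-t}$. Since $s\le t/10$,
\[
|a_{i+1}-a_i|\le C^{\sqrt t}\,n\,e^{2s-3t/4}\le e^{-t/2}.
\]
Therefore $|a_j|\ge\frac12e^{-2s}-ne^{-t/2}\ge\frac14e^{-2s}$. By induction $a_{\bar n}\ne0$, which contradicts $\phi_{\bar n}=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
By Proposition~\ref{allelem} and Lemma~\ref{count}, we only have to bound $\EE R_E(t)$ for large $t$, uniformly in $|E-E_0|<r$. Let $s=\log(1/d(E))$, which may be infinite.

If $s\le t^{2/3}$, apply Lemma~\ref{thin} at the scale $t^{2/3}$, together with the trivial bound $R_E\le n$. This gives $\EE R_E(t)\le Ct^2e^{-ct^{1/3}}\le C$.

In the remaining cases $E_0$ is elementary and $|E-E_0|=e^{-s}$. If $t^{2/3}<s\le t/10$, Lemmas~\ref{diffusive} and~\ref{thin} give
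\[
\EE R_E(t)\le C\,(t/s)^2e^{-ct/s}\le C .
\]
If $s>t/10$, Lemma~\ref{diffusive} gives $\EE R_E(t)\le\EE R_E(t/10)\le C$.
\end{proof}

\section{Examples and consequences}\label{sec:last}

\begin{proposition}\label{nonempty}
For every $\alpha>0$, the set $\Us^\alpha$ of potentials $f\in\Hs^\alpha$ with $2L_f>\alpha$ somewhere on $\Ss_f$ is open and nonempty. Every nonconstant locally constant potential belongs to $\Us^\alpha$ for all small $\alpha$.
\end{proposition}

\begin{proof}
Openness follows from Corollary~\ref{stable}. Let $Z$ be a clopen set that contains one periodic orbit and misses another, and let $f=\lambda\one_Z$ with $\lambda$ large. Then $\Ss_f$ contains $I=[-2,2]$ and $I+\lambda$. We have $u_I+u_{I+\lambda}\ge\log\lambda-C$ everywhere. By~\eqref{mean}, $L_f\ge\frac12\log\lambda-C$ somewhere on $\Ss_f$.

A nonconstant locally constant potential takes finitely many values, and it is not periodic because $T$ is mixing. By Kotani's theorem~\cite{Kot}, its LE is positive Lebesgue almost everywhere. Its spectrum contains intervals, so the LE is positive somewhere on it.
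\end{proof}

The example in the next proof is a discrete version of the operator associated with diffusion in a random force field, whose logarithmic singularity is well known in physics~\cite{BCGL}.

\begin{proof}[Proof of Corollary~\ref{corLC}]
A locally constant potential belongs to every $\Hs^\alpha$. So the first assertion follows from Theorem~\ref{thm2} and the compactness of the spectrum.

For the second, let $\xi$ be locally constant, with mean zero and with nonzero sum along some periodic orbit. Its Birkhoff sums satisfy a central limit theorem with positive variance. Put $f=e^{\xi}+e^{-\xi\circ T^{-1}}$. The sequence defined by $\psi_0=1$ and $\psi_{j+1}=e^{\xi(T^jx)}\psi_j$ solves $H_x\psi=0$. By the central limit theorem and the Markov property, both $\psi_n$ and $\psi_{-n}$ are at most $e^{-\sqrt n}$ with probability at least $c$, for all large $n$. In that case $\psi\one_{[-n,n]}$ is a $(Ce^{-\sqrt n},0)$-quasi-eigenfunction. Using centers spaced $2n+3$ apart, we obtain $N([-r,r])\ge c\,(\log\frac1r)^{-2}$ for all small $r$.
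\end{proof}

\begin{proof}[Proof of Corollary~\ref{corLE}]
Outside $\Ss_f$ the LE is analytic. Let $f$ be any element of $\Hs^\alpha$ and let $2L(E_0)<\alpha$. For $E$ near $E_0$ and small $\eta$, formula~\eqref{thouless} and Theorem~\ref{thm2} give
\[
0\le L(E+i\eta)-L(E)=\int_0^\infty N([E-r,E+r])\,\frac{\eta^2\,dr}{r(r^2+\eta^2)}\le\frac C{\log(1/\eta)},
\]
as one sees by splitting the integral at $r=\sqrt\eta$. Also $|L(E+i\eta)-L(E'+i\eta)|\le|E-E'|/\eta$. Taking $\eta=|E-E'|^{1/2}$ shows that $L$ is $1$-log-H\"older near $E_0$.

Now let $f\in\Rs^\alpha$, $E\in\Ss_f$ and $2L(E)\ge\alpha$. By Theorem~\ref{thm1} there are intervals $I\to E$ with $N(I)\log\frac1{|I|}\ge L(E)/17$. For $E'\in I$ and $\eta=|I|^{1/2}$, formula~\eqref{thouless} gives $L(E')\le L(E'+i\eta)-L(E)/34$. By upper semicontinuity on $\C$, we conclude that $\liminf_{E'\to E}L(E')<L(E)$.
\end{proof}

Two questions remain open. What is the exact generic value of the upper limit in Theorem~\ref{thm1}(a)? And since the correction in Proposition~\ref{perturb} depends on both the past and the future, is the IDS $2$-log-H\"older at all energies for every H\"older potential that depends on only one of them?

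\end{document}
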